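\documentclass{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Massive SLE$_8$ and the scaling limit of the massive spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Makarov and Smirnov proposed the contour of the wired tree in a massive spanning forest as an off-critical version of the Peano curve of the uniform spanning tree. They derived a formal Loewner equation for its scaling limit, massive SLE$_8$, and asked whether this equation is well defined. We prove that it has a unique weak solution in every bounded simply connected domain and that this solution is generated by a continuous curve. In smooth domains, we show that this curve is the scaling limit of the discrete contour. Massive SLE$_8$ is singular with respect to SLE$_8$ on every time interval: it is nowhere dense, although each of its arcs has positive area. Uniqueness is obtained by coupling an arbitrary solution of the equation with the forest.
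\end{abstract}

\section{Introduction}

Interfaces in several critical planar lattice models converge to Schramm's curves SLE$_\kappa$ \cite{Sch}. If a parameter of the model tends to its critical value at a suitable speed, a correlation length survives in the limit and conformal invariance is lost. Makarov and Smirnov \cite{MS} proposed to describe the resulting curves by adding a drift to the driving function of SLE$_\kappa$, chosen so that a massive observable becomes a martingale. They listed five models, with $\kappa=2,3,4,16/3$ and $8$, and set two problems. Problem~A is to derive the stochastic differential equation for the driving function. Problem~B is to show that this equation has a unique solution and that the solution is the scaling limit of the interface.

Much of this programme has been carried out. Chelkak and Wan \cite{CW} treated massive loop-erased random walk ($\kappa=2$), and Papon \cite{Pap} the massive harmonic explorer ($\kappa=4$). For the FK-Ising model, Park \cite{Park} proved convergence of the massive observable, and the preprint \cite{OAI} proves convergence of the interface to the unique massive SLE$_{16/3}$ whose drift has locally finite energy. Absolute continuity with respect to SLE$_3$ for the thermally perturbed spin interface is treated by Feng \cite{Feng}. In these four cases the massive law is, at least locally, absolutely continuous with respect to the critical one.

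The fifth case, $\kappa=8$, is different. As for near-critical percolation \cite{NW}, the limit should be singular, so Girsanov's theorem gives neither existence nor uniqueness. Makarov and Smirnov wrote a formal expression for the drift and asked for an interpretation of it and a proof that the equation is well defined \cite[Section~2.3]{MS}. To our knowledge this case has remained open. We solve both problems for it.

\subsection{Main results}

Fix $m>0$. Let $\Omega^\delta$ be a simply connected piece of $\delta\mathbb{Z}^2$ whose boundary is split by two points $a^\delta,b^\delta$ into a wired arc and a free arc. Consider the spanning forests in which one tree contains the wired arc and every other tree carries a marked vertex, its root. The \emph{massive spanning forest} gives such a forest the weight $(m^2\delta^2)^{\#\text{roots}}$. Its \emph{interface} $\gamma^\delta$ follows the contour of the wired tree from $a^\delta$ to $b^\delta$, keeping this tree on its left. For $m=0$ this is the Peano curve of the uniform spanning tree, which converges to SLE$_8$ \cite{LSW}.

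In \cite{MS} the weight is stated per component. The roots are what makes the massive harmonic measure a martingale, so the rooted model is the one to which their equation refers. We say nothing about unrooted forests.

Now let $\Omega$ be a bounded simply connected domain with two distinct prime ends $a,b$, and let $\phi:\Omega\to\HH$ be conformal with $\phi(a)=0$ and $\phi(b)=\infty$. Given a continuous driving function $W$ with Loewner maps $g_t$, put $Z_t=g_t\circ\phi-W_t$, and let $\Omega_t$ be the domain of $Z_t$. Let $G_t^m$ be the Green function of $-\Delta+m^2$ in $\Omega_t$, with Dirichlet conditions where $Z_t<0$ and Neumann conditions where $Z_t>0$. Set
\[
P_t(z)=\Re\frac1{\sqrt{Z_t(z)}},\qquad P_t^m(z)=P_t(z)-m^2\int_{\Omega_t}G_t^m(z,w)P_t(w)\,dw .
\]
Up to normalization and the choice of sides, the equation of Makarov and Smirnov is
\begin{equation}\label{SDE}
dW_t=\sqrt8\,dB_t-\lambda_t\,dt,\qquad W_0=0,\qquad \lambda_t=\frac{8m^2}{\pi}\int_{\Omega_t}P_t(z)P_t^m(z)\,dz\in[0,\infty].
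\end{equation}
A \emph{weak solution} is a continuous adapted process $W$, on a filtered space carrying a standard Brownian motion $B$, such that $\lambda$ is almost surely locally integrable and \eqref{SDE} holds. We do not assume that the Loewner chain is generated by a curve.

\begin{theorem}\label{thm_SDE}
In every bounded simply connected domain, \eqref{SDE} has a weak solution, and this solution is unique in law. It satisfies $\EE\int_0^T\lambda_t\,dt<\infty$ for all $T$. Its Loewner chain in $\HH$ is almost surely generated by a continuous curve tending to $\infty$.
\end{theorem}

We call this curve, or its image $\gamma$ in $\Omega$, \emph{massive SLE$_8$}. The next theorem has the same assumptions on the domain as the massless result of \cite{LSW}. Curves are compared in the uniform distance modulo reparametrization.

\begin{theorem}\label{thm_cvg}
Suppose that $\partial\Omega$ is a $C^1$ Jordan curve, and that the two boundary arcs of $\Omega^\delta$ are within distance $O(\delta)$ of those of $\Omega$, as curves. Then $\gamma^\delta$ converges in law to massive SLE$_8$ as $\delta\to0$.
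\end{theorem}

Write $h(z)=1-m^2\int_\Omega G_0^m(z,w)\,dw$ for the massive harmonic measure of the wired arc.

\begin{theorem}\label{thm_sing}
Let $\gamma$ be massive SLE$_8$ in a bounded simply connected domain $\Omega$.
\begin{enumerate}
\item[(i)] Almost surely, every arc of $\gamma$ has positive area, and $\gamma$ is nowhere dense. For almost every $z\in\Omega$, $\PP(z\in\gamma)=h(z)$.
\item[(ii)] For $0\le s<t$, the law of $(W_u-W_s)_{u\in[s,t]}$ is singular with respect to that of $\sqrt8$ times a Brownian motion, and $\int_s^t\lambda_u^2\,du=\infty$ almost surely.
\end{enumerate}
\end{theorem}

Thus the drift is both monotone and absolutely continuous, but its density is not square integrable on any interval.

\subsection{Outline of the proof}

In Section~\ref{sec_tight} we realize the forest as a subset of the uniform spanning tree. Every subsequential limit $\tilde\gamma$ of the interface is then SLE$_8$ with a family of loops removed, and we show that each of its arcs still has positive area.

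In Section~\ref{sec_mart} we construct a solution of \eqref{SDE}. We also show that, for any solution, $G_t^m$ is a local martingale whose increments have rank one. This is the analogue for mixed boundary conditions of the massive Hadamard formula in \cite{MS,CW,Pap}.

The main step is Section~\ref{sec_char}. The probability that the forest contains given pieces of branches is a determinant in the Green function, and a determinant is affine in directions of rank one. These probabilities are therefore martingales along \emph{every} solution. This lets us couple any solution with the forest so that the branches in $\Omega_t$ have the correct conditional law. A conservation argument shows that the hulls can only absorb a branch starting from its base, and planarity then forces them to be the hulls of $\tilde\gamma$. Uniqueness and convergence follow together. The coupling is inspired by the local sets of Schramm and Sheffield \cite{SS} and by the couplings that Zhan \cite{Zhan} and Dub\'edat \cite{Dub} used for SLE duality.

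Theorem~\ref{thm_sing} is proved in Section~\ref{sec_sing}.

\section{Setup}

\subsection{Assumptions on the domain and Loewner chains}

A \emph{marked domain} is a bounded simply connected domain with a conformal map $Z$ onto $\HH$. Its wired and free arcs correspond to $(-\infty,0)$ and $(0,\infty)$. Its \emph{disc chart} is $\psi=(Z-i)/(Z+i)$, which maps it onto the unit disc $\DD$ and sends the marked points to $\mp1$. Both $(\Omega,\phi)$ and $(\Omega_t,Z_t)$ are marked domains.

Let $Y_t=\Im Z_t$, let $\tau_z$ be the time at which $z$ is absorbed, and let $K_t=\{z:\tau_z\le t\}=\Omega\setminus\Omega_t$. We use the following standard facts \cite{Law}. The function $t\mapsto Y_t(z)$ decreases, and $Y_t^2\ge Y_s^2-4(t-s)$ for $t\ge s$. If $\tau_z<\infty$, then $Z_t(z)\to0$ as $t\uparrow\tau_z$. The set $Z_s(K_t\setminus K_s)$ lies within distance $4\max(\sqrt{t-s},\sup_{[s,t]}|W-W_s|)$ of $0$.

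We also use Wolff's lemma \cite[Proposition~2.2]{Pom}: if $f$ maps $\HH$ conformally into $\DD$ and $0<r<1$, then for some $r'\in(r,\sqrt r)$ the crosscut $f(\HH\cap\{|u|=r'\})$ has length at most $C(\log1/r)^{-1/2}$.

\subsection{Massive Green functions}

In a marked domain, let $X$ be the image under $Z^{-1}$ of Brownian motion in $\HH$, reflected on $(0,\infty)$ and stopped on $(-\infty,0)$. We parametrize $X$ to have generator $\Delta$. With $\zeta=\sqrt{Z(z)}$ and $\zeta'=\sqrt{Z(w)}$, its Green function is
\begin{equation}\label{G}
G(z,w)=\frac1{2\pi}\log\left|\frac{(\zeta+\zeta')(\zeta+\bar\zeta')}{(\zeta-\zeta')(\zeta-\bar\zeta')}\right| .
\end{equation}
This formula gives
\begin{equation}\label{Gbound}
G(z,w)\le\frac1\pi\log\Big(2+\frac{4|Z(z)|}{|Z(z)-Z(w)|}\Big),\qquad
G(z,w)\le C\Big|\frac{Z(w)}{Z(z)}\Big|^{1/2}\ \text{ if }|Z(w)|\le\tfrac12|Z(z)| .
\end{equation}
Put $P=\Re Z^{-1/2}$. By \eqref{Gbound}, $\int G(z,w)P(w)\,dw$ is bounded when $Z(z)$ stays in a compact subset of $\HH$, uniformly over marked subdomains of $\Omega$.

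For measurable $0\le\varrho\le m^2$, let $G^\varrho$ be the Green function of $X$ killed at rate $\varrho$. Set $P^\varrho=P-G^\varrho\varrho P$ and $q(\varrho)=\int\varrho PP^\varrho$. For $\varrho=m^2$ we write $G^m$ and $P^m$. We have $G^\varrho\le G$ and $\int\varrho(w)G^\varrho(z,w)\,dw\le1$. For $\varrho'\le\varrho$, the resolvent identities read
\begin{equation}\label{res}
\begin{gathered}
G^{\varrho'}-G^\varrho=G^\varrho(\varrho-\varrho')G^{\varrho'},\qquad P^{\varrho'}-P^\varrho=G^\varrho(\varrho-\varrho')P^{\varrho'},\\
q(\varrho)-q(\varrho')=\int(\varrho-\varrho')P^\varrho P^{\varrho'},
\end{gathered}
\end{equation}
the last one provided $\int\varrho P^2<\infty$. Hence $G^\varrho\to G^m$ and $P^\varrho\to P^m$ when $\varrho\to m^2$ pointwise, and then $q(\varrho)\to q(m^2)$ if $\int P^2<\infty$. The ratio $P^\varrho/P$ is the survival probability of the Doob transform of $X$ by $P$. As in \cite{CW}, Jensen's inequality gives
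\begin{equation}\label{Jensen}
P\exp\big(-(G\varrho P)/P\big)\le P^\varrho\le P .
\end{equation}

Let $\omega(z,dx)$ be the sub-probability law of the point $x<0$ at which $Z(X)$ is stopped, when $X$ starts at $z$ and is killed at rate $m^2$. Its total mass is $h(z)=1-m^2\int G^m(z,w)\,dw$. Comparison with the massless case gives
\begin{equation}\label{omega}
\omega(z,[-r,0])\le C\,(r/|Z(z)|)^{1/2}.
\end{equation}
Next, $1-h(z)$ is at most the probability that Brownian motion first exits through the free arc, plus $m^2$ times its mean exit time. By the Koebe and Beurling estimates, $h(z)\to1$ as $Z(z)\to x<0$. This convergence is locally uniform in $x$ and uniform over marked subdomains of $\Omega$. In particular $\omega(z,\cdot)$ tends to the unit mass at $x$. For $\Omega_t$, all these objects carry the index $t$.

\subsection{Definition of the discrete model}

Lattice domains are as in \cite[Section~4.1]{LSW}. The wired arc is a simple path of $\delta\mathbb Z^2$, the free arc is a simple path of the dual lattice, and they are joined by short segments through $a^\delta$ and $b^\delta$.

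Each vertex off the wired arc chooses an arrow. The arrow points either to a neighbour, with weight $1$, or to a cemetery, with weight $m^2\delta^2$, in which case the vertex is a root. Configurations containing a cycle are forbidden. The lattice edges carrying arrows form the forest $\sF^\delta$. The \emph{branch} of a vertex is the path obtained by following the arrows, and the vertex is \emph{wired} if its branch ends on the wired arc.

Let $L$ be the graph Laplacian plus $m^2\delta^2$, with Dirichlet conditions on the wired arc, and let $G^\delta=L^{-1}$. By Wilson's algorithm \cite{Wil}, the branch of $z$ is the loop-erasure of the killed random walk associated with $L$. It ends at the root $y$ with probability $m^2\delta^2G^\delta(z,y)$.

Let $\sT^\delta$ be the uniform spanning tree, that is, the model with $m=0$. It is obtained by conditioning on the absence of all edges to the cemetery. By the theorem of Feder and Mihail \cite[Theorem~4.6]{LP}, this conditioning stochastically increases the other edges. We may therefore couple the two models so that
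\begin{equation}\label{dom}
\sF^\delta\subset\sT^\delta .
\end{equation}
The wired tree of $\sF^\delta$ is then $\sT^\delta$ with some subtrees cut off. So $\gamma^\delta$ is the contour of $\sT^\delta$ with the excursions around these subtrees removed. The word \emph{descendant} will always refer to $\sT^\delta$.

\begin{lemma}\label{lem_ball}
Consider a transient nearest-neighbour Markov chain that moves like the killed walk inside the disc $B(y,r)$. Its Green function with pole $y$, normalized like $G^\delta$, differs from that of the killed walk in $B(y,r)$ by at most $C(r,m)$. The same holds for $G^m$ in any marked domain containing $B(y,r)$.
\end{lemma}

\begin{proof}
Let $M$ be the maximum of the Green function outside $B(y,r/2)$. It is attained at the boundary of this disc. From there, the chain is killed before leaving $B(y,r)$ with probability at least $c(r,m)>0$. Hence $M\le C+(1-c)M$, so $M\le C/c$. By the Markov property, the difference in the statement is at most $M$.
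\end{proof}

\subsection{Admissible approximations}

We call lattice domains $(\Omega^\delta)$ an \emph{admissible approximation} of a marked domain if they are uniformly bounded and have disc charts $\psi_\delta$ with the following properties.
\begin{enumerate}
\item[(A1)] $\psi_\delta^{-1}\to\psi^{-1}$ locally uniformly. The image $\Gamma^\delta$ under $\psi_\delta$ of the contour of $\sT^\delta$, parametrized by capacity, converges in law to SLE$_8$, uniformly on $[0,\infty]$.
\item[(A2)] $G^\delta\to G^m$ locally uniformly off the diagonal. For each $z$, the sub-probability law of the point at which the branch of $z$ meets the wired arc, read in the charts, converges to $\omega(z,\cdot)$.
\item[(A3)] Let $I$ be a closed subarc of the open wired arc of $\DD$. The probability that a vertex $v$ is not wired tends to $0$ as $\delta\to0$ and then $\eps\to0$, uniformly over $v$ with $\operatorname{dist}(\psi_\delta(v),I)\le\eps$.
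\end{enumerate}

\begin{lemma}\label{lem_adm}
The approximations in Theorem~\ref{thm_cvg} are admissible, and $\psi_\delta^{-1}\to\psi^{-1}$ uniformly on $\overline\DD$. Every marked domain has an admissible approximation.
\end{lemma}

\begin{proof}
In the setting of Theorem~\ref{thm_cvg}, the charts converge uniformly by Rad\'o's theorem \cite{Pom}. The convergence of the contour in (A1) is \cite[Theorems~4.7 and~4.8]{LSW}, and (A3) follows from the Beurling estimate.

For (A2), let $u^\delta=G^\delta(z,\cdot)$. Outside a small disc around $z$ it is bounded, by Lemma~\ref{lem_ball}, and it has bounded Dirichlet energy there, by Caccioppoli's inequality. Along a subsequence it converges locally uniformly, together with its gradient, to a function $u$. By the Beurling estimate, $u$ vanishes on the wired arc. For smooth $f$ vanishing near the closed wired arc,
\[
\sum_{\text{edges}}\nabla u^\delta\,\nabla f+m^2\delta^2\sum_{\text{vertices}}u^\delta f=f(z)+o(1).
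\]
By the Cauchy--Schwarz inequality, a thin boundary layer contributes little to these sums. So $\int(\nabla u\cdot\nabla f+m^2uf)=f(z)$. This is the weak form of the mixed boundary problem, whence $u=G^m(z,\cdot)$. The same argument applies to the solution with smooth data on the wired arc, and gives the convergence of the exit law.

For a general marked domain, let $D_j=\psi^{-1}((1-1/j)\DD)$, with the obvious marked points. These domains are smooth, and their massless Green functions and exit laws converge to those of the given domain. By \eqref{Gbound} and \eqref{res}, removing the mass outside a large compact set changes $G^m$ by little, uniformly in $j$. Hence the massive objects converge as well. The functions $h$ of the domains $D_j$ tend to $1$ at the wired arc uniformly in $j$. In each $D_j$, their discrete versions converge uniformly on sets away from the free arc, by the first part and the Beurling estimate. It remains to approximate $D_j$ as in the first part and to let $j\to\infty$ slowly as $\delta\to0$.
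\end{proof}

The last construction only involves countably many choices, and can be made measurably when the domain is random.

From now on we fix an admissible approximation of $\Omega$. Curves, distances and diameters are read in the disc charts $\psi_\delta$ and $\psi$, and we write $a,b$ for $\mp1$. By the Beurling estimate, the images of lattice edges have uniformly vanishing diameters.

\section{Tightness}\label{sec_tight}

We use three almost sure properties of an SLE$_8$ curve $\Gamma$ from $a$ to $b$ in $\DD$.
\begin{enumerate}
\item[(S1)] For $0<s<\infty$, the sets $\DD\setminus\Gamma[0,s]$ and $\DD\setminus\Gamma[s,\infty]$ are connected, $b\notin\Gamma[0,s]$, and $a\notin\Gamma[s,\infty]$.
\item[(S2)] Almost every point of $\DD$ is visited exactly once, and every arc of $\Gamma$ has nonempty interior. The visiting times of such points, which we call \emph{simple times}, are therefore dense.
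\item[(S3)] Given a compact subset of $\DD$ and $\nu>0$, every arc of $\Gamma$ in this set whose diameter $d$ is small enough has area at least $d^{2+\nu}$.
\end{enumerate}
The first two express that SLE$_8$ is space-filling and reversible, and that the boundaries of its hulls have zero area \cite{LSW,RS}. The third is \cite[Proposition~3.4]{GHM}. It is stated there for the whole-plane curve, and passes to the chordal curve by the Markov property and conformal invariance.

\subsection{Branches}

The next lemma is a form of Schramm's results on the trunk of the spanning tree \cite{Sch}. We derive it from (A1) because we need it for all admissible approximations.

\begin{lemma}\label{lem_trunk}
Suppose that $\Gamma^\delta\to\Gamma$ uniformly, where $\Gamma$ satisfies (S1) and (S2). Let $v^\delta\to v$ be vertices.
\begin{enumerate}
\item[(a)] If $v$ is on the closed free arc, the set of descendants of $v^\delta$ has vanishing diameter.
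\item[(b)] If $v$ is on the closed wired arc, the branch of $v^\delta$ in $\sT^\delta$ has vanishing diameter.
\item[(c)] If $w^\delta\to v$ lies on this branch, the part of the branch between $v^\delta$ and $w^\delta$ has vanishing diameter.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by contradiction, passing to subsequences freely. The contour follows one side of the branch of $v^\delta$ before its first visit to $v^\delta$, and the other side after its last visit.

(a) Let $s_1<s_2$ be the limits of these two visiting times, and $\ell$ the limit of the branch. Then $\ell\subset\Gamma[0,s_1]\cap\Gamma[s_2,\infty]$. By (S1), $\ell$ avoids $a$ and $b$. It joins the free arc to the wired arc, so it separates $a$ from $b$. Take a simple time $s\in(s_1,s_2)$. By (S1), $\Gamma(s)$ is joined to $b$ off $\Gamma[0,s_1]$, and to $a$ off $\Gamma[s_2,\infty]$. So $a$ is joined to $b$ off $\ell$, a contradiction.

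(b), (c) Let $\ell^\delta$ be the path in question and $\ell$ its limit. Choose vertices $y^\delta\in\ell^\delta$ tending to some $y\ne v$. Let $s^-<s_*<s^+$ be the limits of the times at which the contour passes one side of $\ell^\delta$ at $y^\delta$, visits $v^\delta$, and passes the other side at $y^\delta$. Then $\ell\subset\Gamma[0,s_*]\cap\Gamma[s_*,\infty]$, and in particular $a,b\notin\ell$.

Take simple times $s_1,s_2$ close to $s^-,s^+$. By (S1), we can join $a$ to $\Gamma(s_1)$, and $\Gamma(s_2)$ to $b$, by paths in $\DD$ avoiding $\ell$. Complete them with the short pieces of $\Gamma^\delta$ leading to $y^\delta$. For small $\delta$ we obtain a path from $a$ to $b$ that stays away from $v$ and crosses $\ell^\delta$ exactly once. On the other hand, adding a short segment near $v$ to $\ell^\delta$ gives a closed curve in case (c), and a curve with both ends on the open wired arc in case (b). A path from $a$ to $b$ must cross either curve an even number of times.
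\end{proof}

\begin{lemma}\label{lem_piece}
Let $z\in\Omega$ and $\rho>0$. There is a compact set $Q\subset\Omega$ such that, for small $\delta$, the branch of $z$ in $\sF^\delta$ satisfies one of the following with probability at least $1-\rho$. Either it stays in $Q$ and ends at a root, or it ends on the wired arc and its part after the first exit from $Q$ has diameter at most $\rho$.
\end{lemma}

\begin{proof}
By (A2) and the identity $h+m^2\int G^m=1$, the root of the branch, if there is one, lies in a fixed compact set with high probability. By \eqref{dom} the branch is a path of $\sT^\delta$. So each of its vertices cuts it into two parts, one of which consists of descendants of that vertex. If $z$ is wired, this is the part containing $z$. By Lemma~\ref{lem_trunk}(a) and Skorokhod's theorem, with high probability the branch avoids a fixed neighbourhood of the closed free arc.

The rest of the circle is a closed subarc $I$ of the wired arc. By (A3) and the Markov property, the walk is unlikely to come very close to $I$ and then be killed. By Lemma~\ref{lem_trunk}(b), a wired branch that comes very close to $I$ has a small remaining part with high probability.
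\end{proof}

\subsection{Subsequential limits}

Let $z_1,z_2,\dots$ be independent uniform points of $\Omega$, independent of the forest. Let $\eta_i^\delta$ be the branch in $\sF^\delta$ of the vertex nearest to $z_i$, and $\xi_i^\delta$ the indicator that this vertex is wired. Let $\cE^\delta\subset[0,\infty]$ be the closed set of times of $\Gamma^\delta$ that are kept in $\gamma^\delta$.

Paths of $\sT^\delta$ are obtained from pieces of the contour by removing loops, so they inherit its modulus of continuity. Hence the family $(\Gamma^\delta,\cE^\delta,(z_i,\eta_i^\delta,\xi_i^\delta)_i)$ is tight, with the Hausdorff topology for $\cE^\delta$. Let $(\Gamma,\cE,(z_i,\eta_i,\xi_i)_i)$ be a subsequential limit, realized as an almost sure limit.

A \emph{gap} is a component $(s,s')$ of the complement of $\cE$. It is a limit of removed excursions, so $\Gamma(s)=\Gamma(s')$. Let $\tilde\gamma$ be equal to $\Gamma$ on $\cE$ and constant on the closure of each gap. Then $\gamma^\delta\to\tilde\gamma$. By (S2), $\Gamma$ visits $z_i$ at a single time $s_i$, which is the limit of the discrete visiting times.

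\begin{proposition}\label{prop_limit}
The following hold almost surely.
\begin{enumerate}
\item[(i)] $\xi_i=1$ if and only if $s_i\in\cE$, that is, if and only if $z_i\in\tilde\gamma$.
\item[(ii)] If $\xi_i=0$, then $\eta_i\subset\DD$. If $\xi_i=1$, then $\eta_i$ is a simple curve, which lies in $\DD$ except for its endpoint on the open wired arc.
\item[(iii)] If $\tilde\gamma$ is not constant on a time interval $I$, then $\tilde\gamma(I)$ has positive area, and $s_i\in I$ for some $i$ with $\xi_i=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_ball}, uniformly for $z$ in a compact set and for small $\delta$,
\begin{equation}\label{root}
\PP(\text{the branch of $z$ ends at a root within distance $r$ of $z$})\le Cr^2\log(1/r).
\end{equation}
If $s_i\notin\cE$, then clearly $\xi_i=0$. Suppose that $s_i\in\cE$ and $\xi_i=0$. A simple time is not an endpoint of a gap, so $z_i$ lies in a removed subtree of vanishing diameter. This has probability zero by \eqref{root}, which proves (i). Part (ii) follows from Lemmas~\ref{lem_trunk} and~\ref{lem_piece}.

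For (iii), we first show that no nonconstant arc $\tilde\gamma(I)$ lies in $\partial\DD$. If one did, we could shrink $I$ so that the arc lies in the open free arc or in the open wired arc. The vertices along the corresponding piece of $\gamma^\delta$ form a connected set. In the first case they are all descendants of one of them, contradicting Lemma~\ref{lem_trunk}(a). In the second case, by Lemma~\ref{lem_trunk}(b), the endpoints of their branches approach two distinct boundary points. The contour visits vertices in the order of these endpoints. By (A2), almost surely every subarc of the wired arc contains the endpoint of some $\eta_i$ with $\xi_i=1$. Thus $z_i\in\tilde\gamma(I)$ for some $i$, a contradiction.

Now suppose that $\tilde\gamma(I)$ is nonconstant and has zero area. Only finitely many gaps have images of diameter above a given size. So we can shrink $I$, keeping $\tilde\gamma$ nonconstant, until its endpoints are in $\cE$ and $\Gamma(I)$ lies in a compact subset of $\DD$. Fix $\nu=1/10$. By \eqref{root}, the images of the gaps of diameter less than $r$ cover an expected area $O(r^2\log(1/r))$ of any compact set. By the Borel--Cantelli lemma, this area is at most $r^{2-\nu}$ for all small dyadic $r$.

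By (S2) and (S3), $I$ contains $O(r^{-2\nu})$ gaps with diameter in $[r/2,r)$, and hence $O(r^{-2\nu})$ gaps of diameter at least $r$. Removing the latter leaves $O(r^{-2\nu})$ intervals. Their images under $\Gamma$ have total area at most $r^{2-\nu}$, so by (S3) each has diameter at most $r^{(2-\nu)/(2+\nu)}$. The union of these images is connected and contains $\tilde\gamma(I)$. Therefore
\[
\operatorname{diam}\tilde\gamma(I)\le Cr^{-2\nu+(2-\nu)/(2+\nu)}\longrightarrow0\quad\text{as }r\to0,
\]
a contradiction. Finally, the points $z_i$ are independent of $(\Gamma,\cE)$. They therefore meet $\Gamma(\cE\cap I)$ for every rational interval $I$ for which this set has positive area.
\end{proof}

\section{The martingale observables and existence of a solution}\label{sec_mart}

\subsection{A regularized equation}

Let $W$ be a continuous semimartingale with $\langle W\rangle_t=8t$. Since $dZ_t=2\,dt/Z_t-dW_t$, It\^o's formula and \eqref{G} give
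\begin{equation}\label{Had}
d\sqrt{Z_t}=-\frac{dW_t}{2\sqrt{Z_t}},\qquad dG_t(z,w)=-\frac1\pi P_t(z)P_t(w)\,dW_t .
\end{equation}

We regularize the drift by removing the mass at points that come close to the tip. For $\eps>0$, let $\theta_0=0$ and
\[
\theta_{k+1}=\inf\{t>\theta_k:|W_t-W_{\theta_k}|\ge\eps/4\}\wedge(\theta_k+\eps^2/16).
\]
Let $\Omega[\eps]$ be the set of points of $\Omega$ at Euclidean distance at least $\eps$ from $\partial\Omega$. For $t\in[\theta_k,\theta_{k+1})$, set
\[
\cA^\eps_t=\{z\in\Omega[\eps]:|Z_{\theta_l}(z)|>\eps\text{ for all }l\le k\}.
\]
On this set $|Z_u|\ge\eps/2$ for all $u\le\theta_{k+1}$. Write $G^\eps_t$, $P^\eps_t$ and $\lambda_t^\eps$ for $G^\varrho_t$, $P_t^\varrho$ and $\frac8\pi q_t(\varrho)$, where $\varrho=m^2\one_{\cA_t^\eps}$. Note that $\lambda^\eps$ is bounded.

Between two consecutive times $\theta_k$, the kernel $G_t$ is a semimartingale with values in the Hilbert--Schmidt operators on $L^2(\cA_t^\eps)$, and $G_t^\eps$ is a smooth function of it. By the Sherman--Morrison formula, adding $xP\otimes P$ to $G$ adds
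\[
\frac{x}{1+xq(\varrho)}\,P^\varrho\otimes P^\varrho
\]
to $G^\varrho$. It\^o's formula and \eqref{Had} therefore give, for $t<\tau_z\wedge\tau_w$,
\begin{equation}\label{Ito}
dG_t^\eps(z,w)=-\frac1\pi P_t^\eps(z)P_t^\eps(w)\,(dW_t+\lambda_t^\eps\,dt)+dJ^\eps_t(z,w).
\end{equation}
Here $J^\eps$ is an increasing jump process. If $\mathcal R_k$ is the set removed at time $\theta_k$, then by \eqref{res} the jump at this time is
\begin{equation}\label{jump}
m^2\int_{\mathcal R_k}G^\eps_{\theta_k-}(z,y)\,G^\eps_{\theta_k}(y,w)\,dy .
\end{equation}
The sets $\mathcal R_k$ are disjoint, and $|Z_{\theta_k}|\le\eps$ on $\mathcal R_k$.

\begin{lemma}\label{lem_apriori}
Let $W=\sqrt8B-\Lambda$, where $\Lambda$ is continuous, adapted and nondecreasing, and $\Lambda_0=0$. For every stopping time $\vartheta\le T$ and every $z\in\Omega$,
\[
\EE\int_0^{\vartheta\wedge\tau_z}P_t(z)^2\,dt\le C_T\big(1+(\EE\Lambda_\vartheta)^{1/2}\big).
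\]
If $d\Lambda_t$ is $\lambda_t\,dt$ or $\lambda^\eps_t\,dt$, then both this expectation and $\EE\Lambda_T$ are bounded by a constant depending only on $T$, $m$ and $\Omega$.
\end{lemma}

\begin{proof}
Let $U_t=\Re\sqrt{Z_t(z)}\ge0$. By \eqref{Had}, $dU=-\sqrt2P\,dB+\frac12P\,d\Lambda$. Times at which $|Z_t(z)|>1$ contribute at most $T$ to the integral. We may thus start from the first time at which $|Z_t(z)|\le1$. From then on,
\[
U_t^2\le|Z_t(z)|\le1+2T+\sqrt8\operatorname{osc}_{[0,T]}B+\Lambda_t .
\]
Apply It\^o's formula to $f(U)$, where $f(0)=f'(0)=0$ and $f''=\one_{[0,1]}$. Since $f'\ge0$ and $f(u)\le u$, the expectation of $\int\one_{\{U\le1\}}P^2\,dt$ is at most that of $\sup U$. As $|Z|\le1$ implies $U\le1$, this proves the first claim.

Both $\lambda_t$ and $\lambda^\eps_t$ are at most $\frac8\pi m^2\int_{\Omega_t}P_t^2$. Integrating the first claim over $z$ gives $\EE\Lambda_\vartheta\le C(1+(\EE\Lambda_\vartheta)^{1/2})$. We apply this with $\vartheta=T\wedge\inf\{t:\Lambda_t\ge n\}$ and let $n\to\infty$.
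\end{proof}

\subsection{The observables}

\begin{proposition}\label{prop_mart}
Let $W$ be a weak solution of \eqref{SDE}.
\begin{enumerate}
\item[(i)] For $z\neq w$ and $t<\tau_z\wedge\tau_w$,
\[
dG_t^m(z,w)=-\frac{\sqrt8}{\pi}P_t^m(z)P_t^m(w)\,dB_t .
\]
\item[(ii)] The process $h_t(z)$, $t<\tau_z$, is a bounded local martingale.
\item[(iii)] Fix $s\ge0$. Let $H\subset\overline\HH\setminus\{0\}$ be a closed half-disc centred on $(-\infty,0)$, and let $f$ be smooth on $\overline\HH$ and supported in $H$. Until $z$ is absorbed or the closure of $Z_s(K_t\setminus K_s)$ meets $H$, the process
\[
u_t=\int f\big(Z_s\circ Z_t^{-1}(x)\big)\,\omega_t(z,dx),\qquad t\ge s,
\]
is a bounded local martingale. The integral is over the interval corresponding to $H\cap\mathbb R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Stop when $|Z_t(z)|$ or $|Z_t(w)|$ reaches $r$, and let $\eps\to0$ in \eqref{Ito}. By \eqref{Gbound} and \eqref{jump}, $J^\eps=O(\eps/r)$. Every point of $\Omega_t$ belongs to $\cA^\eps_t$ for small $\eps$, so $G^\eps_t\to G^m_t$ and $P^\eps_t\to P_t^m$. By Lemma~\ref{lem_apriori} and dominated convergence, $\int_0^T|\lambda^\eps_t-\lambda_t|\,dt\to0$. Since $P^\eps_t\le r^{-1/2}$ at $z$ and at $w$, we obtain (i).

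Now stop only when $|Z_t(z)|$ reaches $r$, or at a fixed time. Until then, $z$ stays at a distance from $\partial\Omega_t$ that is bounded below. By Lemma~\ref{lem_ball}, $G^m_t(z,w)\le C+\log^+(1/|z-w|)$. By \eqref{Gbound}, $G_t^m(z,w)\to0$ as $t\uparrow\tau_w$. Extended by $0$ after $\tau_w$, the stopped process $G_t^m(z,w)$ is thus a bounded martingale. With $\tilde f=f\circ Z_s$, we have
\[
h_t(z)=1-m^2\int_\Omega G^m_t(z,w)\,dw,\qquad u_t=\tilde f(z)-\int G_t^m(z,w)\,(-\Delta+m^2)\tilde f(w)\,dw .
\]
Both integrals are against finite measures that do not depend on $t$. Fubini's theorem gives (ii) and (iii).
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop_exist}
Equation \eqref{SDE} has a weak solution.
\end{proposition}

\begin{proof}
By Girsanov's theorem, the equation $dW=\sqrt8\,dB-\lambda^\eps\,dt$ has a weak solution $W^\eps$. We compare $\lambda^\eps$ with a functional that is continuous in $W$. Let $\chi_0$ be continuous and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
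\[
\varrho_t^{[r]}(z)=m^2\,\one_{\Omega[r]}(z)\,\chi_0\Big(\inf_{s\le t}|Z_s(z)|/r\Big),\qquad\lambda_t^{[r]}=\frac8\pi q_t\big(\varrho_t^{[r]}\big).
\]
For fixed $r$, this is a bounded functional of $W$, continuous for uniform convergence on $[0,t]$. For $\eps\le r$ we have $\varrho^{[r]}_t\le m^2\one_{\cA_t^\eps}$, so $\lambda^{[r]}\le\lambda^\eps$. We claim that, for every $T$,
\begin{equation}\label{rem}
\int_0^T\big(\lambda^\eps_t-\lambda_t^{[r]}\big)(W^\eps)\,dt\longrightarrow0\quad\text{in probability as $r\to0$, uniformly in $\eps\le r$.}
\end{equation}

By Lemma~\ref{lem_apriori}, we may stop at $\vartheta=T\wedge\inf\{t:|W_t^\eps|\ge M\}$, with $M$ large and fixed. Let $y=\phi^{-1}(4i\sqrt T)$. Up to time $\vartheta$, the point $Z_t(y)$ stays in a fixed compact subset of $\HH$. Hence $P_t^\eps(y)\ge c>0$ by \eqref{Jensen}.

Let $\vartheta_z$ be the first time at which $|Z_t(z)|\le2r$. Consider $N_t=G_t^\eps(z,y)$ from time $\vartheta_z$ until $\vartheta$, for as long as $z\in\cA^\eps_t$. By \eqref{Gbound}, $N$ starts below $C\sqrt r$. It stays below $C$, because $Y_t(z)\le2r$. By \eqref{Ito}, it is the sum of a continuous martingale and an increasing jump process. Call $J(z)$ the total increase of the latter. Since $0\le N\le C$, It\^o's formula for $N^2$ shows that the expected bracket of the martingale is at most $C(\sqrt r+\EE J(z))$.

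In \eqref{jump}, with $w$ replaced by $y$, the integral of $m^2G^\eps_{\theta_k-}(z,\cdot)$ over $z\in\cA^\eps_{\theta_k-}$ is at most $1$, and the other factor is $O(\sqrt\eps)$. Hence $\int J(z)\,dz\le C\sqrt\eps$. Using the lower bound on $P^\eps_t(y)$, we get
\[
\EE\int_0^\vartheta\int_{\cA^\eps_t}\one_{\{t\ge\vartheta_z\}}P_t^\eps(z)^2\,dz\,dt\le C\sqrt r .
\]
By \eqref{res},
\[
\lambda_t^\eps-\lambda_t^{[r]}\le\frac{8m^2}\pi\int_{\cA_t^\eps}\big(\one_{\{t\ge\vartheta_z\}}+\one_{\{z\notin\Omega[r]\}}\big)P_t^\eps(z)P_t(z)\,dz .
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem_apriori}, the expected integral of this up to $\vartheta$ is at most $C(r^{1/4}+\operatorname{area}(\Omega\setminus\Omega[r]))$. This proves \eqref{rem}.

As each $\lambda^{[r]}$ is bounded, \eqref{rem} shows that $(W^\eps,B)$ is tight. In a subsequential limit $(W,B)$, the process $B$ is a Brownian motion in the joint filtration. The process $\Lambda=\sqrt8B-W$ is nondecreasing, with $\EE\Lambda_T<\infty$. By \eqref{rem} and continuity, $\Lambda_t=\lim_{r\to0}\int_0^t\lambda^{[r]}_s(W)\,ds$. By Lemma~\ref{lem_apriori} and dominated convergence, this limit is $\int_0^t\lambda_s\,ds$.
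\end{proof}

\section{Characterization of the limiting curve}\label{sec_char}

\begin{proposition}\label{prop_char}
Let $W$ be any weak solution of \eqref{SDE}, and let $\tilde\gamma$ be any subsequential limit as in Section~\ref{sec_tight}. They can be coupled so that $\tilde\gamma$ admits a continuous parametrization by capacity, in which it generates the hulls $(K_t)$ of $W$.
\end{proposition}

Take the points $z_i$ independent of $W$. Let $\cF_t$ be generated by these points and by $W$ up to time $t$, and write $\tau_i=\tau_{z_i}$. The proof consists of five claims. The first two construct the coupling, and the last three determine how the hulls meet the branches.

\subsection{Coupling a solution with the forest}

For each dyadic $t$, let $(D_t^\delta)$ be an $\cF_t$-measurable admissible approximation of $\Omega_t$, with $D_0^\delta=\Omega^\delta$. Fix $n$ and $\eps=2^{-k}$. Put $t_l=l\eps^2/16$ and
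\[
Q_t=Q_t^\eps=\{z\in\Omega_t:Y_t(z)\ge\eps,\ |\phi(z)|\le1/\eps\}.
\]
These compact sets decrease with $t$, and exhaust $\Omega_t$ as $\eps\to0$. For a lattice domain $D$ containing a neighbourhood of a compact set $Q$, let $\Pi(D,Q)$ be the joint law of the branches of $z_1,\dots,z_n$ in the massive forest of $D$, each stopped on first leaving $Q$. A branch starting outside $Q$ is declared empty.

\begin{claim}\label{cl_step}
Let $s=t_l$ and $t=t_{l+1}$. As $\delta\to0$, in probability,
\[
\big\|\EE[\Pi(D_t^\delta,Q_s)\mid\cF_s]-\Pi(D_s^\delta,Q_s)\big\|_{TV}\longrightarrow0 .
\]
\end{claim}

\begin{proof}
We condition on $\cF_s$, and allow constants to depend on it. The open set $O=\{Y_s>\eps/2\}$ is contained in $\Omega_u$ for all $u\le t$. Choose $\chi\in C_c^\infty(O)$ equal to $1$ near $Q_s$, and let $\Sigma$ be the support of $\nabla\chi$.

Write $\mathcal L=-\Delta+m^2$. For $u\in[s,t]$, the kernel $R_u=G_u^m-G_s^m$ is annihilated by $\mathcal L$ in each variable on $O\times O$. It is locally bounded there by Lemma~\ref{lem_ball}, and hence so are its derivatives. The kernel
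\[
\alpha_u(x,y)=\mathcal L_x\mathcal L_y\big[\chi(x)\chi(y)R_u(x,y)\big]
\]
is therefore bounded and supported on $\Sigma\times\Sigma$. Derivatives of solutions of $\mathcal Lf=0$ are integrals of $f$ against smooth kernels. So Proposition~\ref{prop_mart}(i) and the stochastic Fubini theorem give
\begin{equation}\label{rank}
d\alpha_u=-\frac{\sqrt8}\pi\,p_u\otimes p_u\,dB_u,\qquad p_u=\mathcal L(\chi P_u^m).
\end{equation}

Let $\pi$ be a possible value of the stopped branches, and $V$ the set of vertices whose arrows it prescribes. Let $A$ be the matrix whose row $x\in V$ is $\one_x-\one_y$ if $x$ points to $y$, and $m^2\delta^2\one_x$ if $x$ is a root. Let $L$ and $\mathsf G=L^{-1}$ belong to $D_s^\delta$, and let $\mathsf G'$ be the Green function of $D_t^\delta$. Let $L_\pi$ be $L$ with its rows in $V$ replaced by those of $A$. By the matrix-tree theorem, the probability of $\pi$ in $D_s^\delta$ is
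\[
\frac{\det L_\pi}{\det L}=\det(A\mathsf G)_{V\times V}.
\]
Similarly, its probability in $D_t^\delta$ is $\det(A\mathsf G')_{V\times V}$.

Put $\alpha^\delta=L\chi(\mathsf G'-\mathsf G)\chi L$. For small $\delta$, the difference $\mathsf G'-\mathsf G$ is annihilated by $L$ in each variable near the support of $\chi$. So $\alpha^\delta$ is supported within distance $O(\delta)$ of $\Sigma\times\Sigma$. By (A2) and interior estimates for discrete massive harmonic functions, almost surely $\alpha^\delta=\delta^4(\alpha_t+o(1))$ uniformly. Where $\chi=1$, we have $\mathsf G'=\mathsf G+\mathsf G\alpha^\delta\mathsf G$. By Sylvester's identity, the ratio of the two probabilities is
\begin{equation}\label{ratio}
\det(1+\alpha^\delta M_\pi),\qquad M_\pi=\mathsf G_{\cdot\,V}\,\big((A\mathsf G)_{V\times V}\big)^{-1}(A\mathsf G)_{V\,\cdot}\,.
\end{equation}

For $y\notin V$, the function $(\mathsf G-M_\pi)(\cdot,y)$ is annihilated by $A$, and its image under $L$ equals $\one_y$ off $V$. It is therefore $L_\pi^{-1}(\cdot,y)$, the Green function of the chain that follows the arrows on $V$ and moves like the killed walk elsewhere. Since $\Sigma$ is at positive distance from $Q_s$, Lemma~\ref{lem_ball} gives $|M_\pi|\le C$ near $\Sigma\times\Sigma$, uniformly in $\pi$ and $\delta$.

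The determinant in \eqref{ratio} is thus that of the identity plus a matrix of size $O(\delta^{-2})$ with entries $O(\delta^2)$. Expand it in principal minors and apply Hadamard's inequality. This shows that it is bounded, and Lipschitz in the supremum norm of $\delta^{-4}\alpha^\delta$, uniformly in $\pi$ and $\delta$. Hence it equals $N_t(\pi)+o(1)$, uniformly in $\pi$, where
\[
N_u(\pi)=\det(1+\delta^4\alpha_uM_\pi)
\]
and $\alpha_u$ is evaluated at lattice points.

A determinant is affine along any direction of rank one. By \eqref{rank}, the second-order term in It\^o's formula for $N_u(\pi)$ therefore vanishes. So $N_u(\pi)$ is a bounded martingale with $N_s(\pi)=1$, and $\EE[N_t(\pi)\mid\cF_s]=1$. Multiply by the probability of $\pi$ in $D_s^\delta$ and sum over $\pi$. Dominated convergence completes the proof.
\end{proof}

For a limiting branch $\eta_i$, let $\sigma_i(t)$ be the first time at which it meets $K_t\cup\partial\DD$, with $\sigma_i(t)=\infty$ if it never does. This function of $t$ is nonincreasing and right-continuous.

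\begin{claim}\label{cl_coupling}
There is a coupling of $W$ with $(\Gamma,\cE,(z_i,\eta_i,\xi_i)_i)$ in which the following holds for all $i$ and all dyadic $t$, on the event $\{z_i\in\Omega_t\}$. If $\sigma_i(t)<\infty$, then $Z_t(\eta_i(u))$ converges to a point $x_i(t)\in(-\infty,0)$ as $u\uparrow\sigma_i(t)$. Moreover,
\[
\PP\big(\sigma_i(t)<\infty,\ x_i(t)\in dx\mid\cF_t\big)=\omega_t(z_i,dx).
\]
\end{claim}

\begin{proof}
Let $t_N=1/\eps$. Given $W$ and the points, we sample stopped branches $\pi_N,\dots,\pi_0$, in this order. First, $\pi_N$ has law $\Pi(D^\delta_{t_N},Q_{t_N})$. Given $\pi_{l+1}$, we sample $\pi_l$ from $\Pi(D^\delta_{t_{l+1}},Q_{t_l})$, conditioned to reduce to $\pi_{l+1}$ when stopped on leaving $Q_{t_{l+1}}$. On the event that this is undefined, whose probability vanishes with $\delta$, we make an arbitrary choice.

The kernel used at step $l$ is $\cF_{t_{l+1}}$-measurable. By Claim~\ref{cl_step} and backward induction, the conditional law of $\pi_l$ given $\cF_{t_l}$ is $\Pi(D^\delta_{t_l},Q_{t_l})$, up to an error in total variation that tends to $0$ in probability. The case $l=0$ lets us couple everything with $(\sF^\delta,\sT^\delta)$ so that, with probability tending to $1$, $\pi_0$ consists of initial pieces of $\eta_1^\delta,\dots,\eta^\delta_n$. Then so does every $\pi_l$.

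Let $\delta\to0$ along the subsequence defining $\tilde\gamma$. At the same time, let $n\to\infty$ and $\eps\to0$, so slowly that all these errors vanish and that, for each dyadic $t$, the chart of $D^\delta_t$ approaches that of $\Omega_t$ uniformly on $Q^\eps_t$, in probability.

Fix $i$ and a dyadic $t$, which is eventually one of the times $t_l$. Complete the piece of $\eta_i^\delta$ in $Q_t^\eps$ to a branch of $D_t^\delta$, using its conditional law. Let $x^\delta$ be the endpoint of this branch in the disc chart, or a cemetery symbol if it ends at a root. By (A2), the conditional law of $x^\delta$ on the wired arc tends to $\omega_t(z_i,\cdot)$. Given $\rho>0$, Lemma~\ref{lem_piece} provides $\eps'>0$ such that, with probability at least $1-\rho$ for small $\delta$, one of the following occurs when $z_i\in\Omega_t$.
\begin{itemize}
\item The branch $\eta_i^\delta$ stays in $Q_t^{\eps'}$, and $x^\delta$ is the cemetery symbol.
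\item The branch $\eta^\delta_i$ leaves $Q_t^\eps$. Between its first exits from $Q_t^{\eps'}$ and from $Q_t^\eps$, it stays within distance $\rho$ of $x^\delta$ in the disc chart of $\Omega_t$.
\end{itemize}

Extract a joint limit of $W$, the discrete objects and all the variables $x^\delta$, and realize it by Skorokhod's theorem. The map $Z_t$ depends continuously on $W$, locally uniformly in $\Omega_t$, so the alternative above passes to the limit. As $\rho$ is arbitrary, $\sigma_i(t)<\infty$ exactly when the limit of $x^\delta$ is not the cemetery symbol, and $\eta_i$ then converges to this limit in the chart of $\Omega_t$. The conditional law is identified by testing against bounded continuous functions of the points and of $W|_{[0,t]}$, supported in the open set $\{z_i\in\Omega_t\}$.
\end{proof}

We keep the realization in which the discrete branches and contours converge almost surely.

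\subsection{How the hulls absorb the branches}

Let $\vartheta$ be the first time at which the hulls meet a given compact set, and let $T$ be a large integer. Take the first time at which $|Z_t|\le1/n$ somewhere on this set, round it up to a fine enough dyadic grid, and cap it at $T$. This gives stopping times $S_n$, each with finitely many dyadic values, such that almost surely $S_n\to\vartheta\wedge T$ and $S_n<\vartheta$ for large $n$. We say that they \emph{announce} $\vartheta$. Claim~\ref{cl_coupling} holds at each time $S_n$.

\begin{claim}\label{cl_cons}
Almost surely, the following hold for every $i$.
\begin{enumerate}
\item[(i)] For $t<\tau_i$, we have $\sigma_i(t)<\infty$ if and only if $\xi_i=1$.
\item[(ii)] Let $\xi_i=1$, let $s$ be dyadic, and let $s<t<\tau_i$. If $x_i(s)$ is not in the closure of $Z_s(K_t\setminus K_s)$, then $\sigma_i(t)=\sigma_i(s)$.
\end{enumerate}
\end{claim}

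\begin{proof}
(i) By Proposition~\ref{prop_limit}(ii), $\xi_i=\one_{\{\sigma_i(0)<\infty\}}\le\one_{\{\sigma_i(t)<\infty\}}$. Let $S_n$ announce $\tau_i$. By Claim~\ref{cl_coupling} and Proposition~\ref{prop_mart}(ii),
\[
\PP\big(\sigma_i(S_n)<\infty,\ S_n<\tau_i\big)=\EE\big[h_{S_n}(z_i);\,S_n<\tau_i\big]\longrightarrow\EE\,h_0(z_i)=\EE\,\xi_i .
\]
The inequality is therefore almost surely an equality for all $t<\tau_i\wedge T$.

(ii) Work on the event $\{z_i\in\Omega_s\}$. Take $H$ and $f\ge0$ as in Proposition~\ref{prop_mart}(iii), with $z=z_i$. Let $\vartheta$ be the stopping time described there, and let $S_n\ge s$ announce it. For dyadic $t\in[s,\vartheta)$, let $F_t=f(Z_s\circ Z_t^{-1}(x_i(t)))$ if $x_i(t)$ exists and lies in the interval corresponding to $H\cap\mathbb R$. Otherwise, let $F_t=0$.

If $F_t>0$, then at time $\sigma_i(t)$ the branch converges to a boundary point of $\Omega_s$, so $\sigma_i(t)=\sigma_i(s)$. Hence
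\[
F_t\le F_s\,\one_{\{\sigma_i(t)=\sigma_i(s)\}} .
\]
By Claim~\ref{cl_coupling} and Proposition~\ref{prop_mart}(iii), $\EE[F_{S_n};S_n<\vartheta]\to\EE F_s$. So, almost surely on $\{F_s>0\}$, we have $\sigma_i(t)=\sigma_i(s)$ for all $t\in[s,\vartheta\wedge T)$. A countable family of pairs $(H,f)$ gives (ii).
\end{proof}

\begin{claim}\label{cl_mono}
Almost surely, if $\xi_i=1$ and $t<\tau_i$, then $\eta_i$ stays in $K_t\cup\partial\DD$ after time $\sigma_i(t)$.
\end{claim}

\begin{proof}
Drop the index $i$, and parametrize $\eta$ injectively. Suppose that $\eta(v)\in\Omega_t$ for some $v>\sigma(t)$. Let $t_*=\inf\{u:\sigma(u)<v\}\le t$. Since $\eta$ meets $\partial\DD$ only at its endpoint and $\sigma$ is right-continuous, we have $t_*>0$. Also $\sigma(u)\ne v$ for $u\le t$. Thus $\sigma(t_*)<v<\sigma(s)$ for all $s<t_*$.

Let $s\uparrow t_*$ along dyadic times. The closure of $Z_s(K_{t_*}\setminus K_s)$ lies within distance $r_s\to0$ of the origin. It contains $Z_s(\eta(\sigma(t_*)))$. By Claim~\ref{cl_cons}(ii), it also contains $x(s)$. In contrast, $Z_s(\eta(v))$ stays away from $0$. Wolff's lemma gives a crosscut of $\Omega_s$, of vanishing length, which $\eta$ must meet once during $(\sigma(t_*),v)$ and again during $(v,\sigma(s))$. The crosscut ends on $\partial\Omega_s$, so it stays away from $\eta(v)$. In the limit, $\eta$ visits the same point before and after time $v$. This contradicts Proposition~\ref{prop_limit}(ii).
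\end{proof}

\begin{claim}\label{cl_order}
Almost surely, if $\xi_i=\xi_k=1$, if $t<\tau_i\wedge\tau_k$ is dyadic and if $x_i(t)<x_k(t)$, then $s_k\le s_i$.
\end{claim}

\begin{proof}
Let $R$ be the preimage under $Z_t$ of the rectangle $[-M,M]\times[\eps,M]$. Let $\ell$ be the preimage of the ray $i[M,\infty)$, which joins $R$ to $b$. Take $M$ large and $\eps$ small. By Claims~\ref{cl_coupling} and~\ref{cl_mono}, the curves $\eta_i$ and $\eta_k$ avoid $\ell\cup\{b\}$. They leave $R$ for the last time through its bottom side, near $x_i(t)$ and $x_k(t)$ respectively.

The same is true of $\eta_i^\delta$ and $\eta_k^\delta$ for small $\delta$. Their last points in $R$ are distinct, so the two branches have not merged before these points. From there on, they run to the wired arc in the simply connected domain $\DD\setminus(R\cup\ell)$, without crossing each other. By planarity, the one that starts further to the right on the bottom side lies on the side of the other that faces $a$. The contour therefore visits $z_k$ before $z_i$.
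\end{proof}

\subsection{Proof of Proposition \ref{prop_char}}

Define
\[
s(t)=\inf\{s_i:\xi_i=1,\ \tau_i>t\}.
\]
This is finite. Indeed, at any dyadic time $u>t$, the function $h_u$ tends to $1$ at the wired arc, so Claims~\ref{cl_coupling} and~\ref{cl_cons}(i) give some $i$ with $\xi_i=1$ and $\tau_i>u$. We show that, almost surely, for all $t$,
\begin{equation}\label{comp}
\Omega_t\text{ is a connected component of }\DD\setminus\tilde\gamma[0,s(t)].
\end{equation}
If $\xi_k=1$ and $s_k<s(t)$, then $z_k\in K_t$. By Proposition~\ref{prop_limit}(iii), it follows that $\tilde\gamma[0,s(t)]\subset K_t\cup\partial\DD$. So $\Omega_t$ is contained in one component.

For the converse, let $\beta\subset\DD$ be a connected finite union of closed discs with rational centres and radii, and let $y\in\beta$ be rational. Let $\vartheta$ be the first time at which the hulls meet $\beta$. It suffices to show that, for each $i$ and $T$, almost surely on the event
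\[
\mathcal B=\{\xi_i=1,\ \vartheta<T\wedge\tau_y\wedge\tau_i\},
\]
the set $\beta$ meets $\tilde\gamma[0,s_i]$. Indeed, by compactness, every such $\beta$ that meets both $\Omega_t$ and $K_t$ then meets $\tilde\gamma[0,s(t)]$.

Let $S_n$ announce $\vartheta$, and put $r_n=\min_\beta|Z_{S_n}|$. On $\mathcal B$ we have $r_n\to0$, while $|Z_{S_n}(y)|$ and $|Z_{S_n}(z_i)|$ stay bounded below. By Wolff's lemma, the preimage under $Z_{S_n}$ of some semicircle of radius in $(r_n,\sqrt{r_n})$ has vanishing length. For large $n$ this crosscut meets $\beta$.

Choose an $\cF_{S_n}$-measurable index $k_n$ such that $z_{k_n}\in\Omega_{S_n}$ is within distance $1/n$ of the crosscut and
\[
\omega_{S_n}\big(z_{k_n},[-2\sqrt{r_n},0]\big)\ge1-2^{-n}.
\]
This is possible because the points are dense and the measure in question tends to $1$ at the wired end of the crosscut. By Claim~\ref{cl_coupling} and the Borel--Cantelli lemma, for large $n$ the point $x_{k_n}(S_n)$ exists and is at least $-2\sqrt{r_n}$. Then $\xi_{k_n}=1$ by Claim~\ref{cl_cons}(i).

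On the other hand, \eqref{omega} and Claim~\ref{cl_coupling} give $\PP(\mathcal B,\ x_i(S_n)\ge-2\sqrt{r_n})\to0$. Along a subsequence, Claim~\ref{cl_order} therefore gives $s_{k_n}\le s_i$, so that $z_{k_n}\in\tilde\gamma[0,s_i]$. Since $\operatorname{dist}(z_{k_n},\beta)\to0$, the set $\beta$ meets $\tilde\gamma[0,s_i]$. This proves \eqref{comp}.

Let $2c(s)$ be the half-plane capacity of the hull generated by $\tilde\gamma[0,s]$. By (S1) it is finite for $s<\infty$, and \eqref{comp} says that $c(s(t))=t$. The nondecreasing function $c$ thus maps $[0,\infty)$ onto $[0,\infty)$, so it is continuous.

Suppose that $\tilde\gamma$ is not constant on $[u,v]$. By Proposition~\ref{prop_limit}(iii), it visits some $z_i$ at a time $s_i\in(u,v)$. By (S1), $z_i$ is joined to $b$ off $\Gamma[0,u]$, which contains $\tilde\gamma[0,u]$. Hence $c(u)<c(v)$. It follows that $t\mapsto\tilde\gamma(s(t))$ is a continuous parametrization of $\tilde\gamma$ by capacity. By \eqref{comp}, it generates the hulls $K_t$. \qed

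\subsection{Reformulation and proof of Theorems \ref{thm_SDE} and \ref{thm_cvg}}

\begin{theorem}\label{thm_final}
In any marked domain, \eqref{SDE} has a weak solution, which is unique in law and is generated by a continuous curve from $a$ to $b$ in the disc chart. For every admissible approximation, $\psi_\delta(\gamma^\delta)$ converges in law to this curve.
\end{theorem}

\begin{proof}
Existence is Proposition~\ref{prop_exist}. Fix one admissible approximation and one subsequential limit $\tilde\gamma$. By Proposition~\ref{prop_char}, every weak solution has the law of the driving function of $\tilde\gamma$. This proves uniqueness, and shows that the solution is generated by a curve.

A Loewner chain is generated by at most one continuous curve. Indeed, such a curve must be at $y$ at time $\tau_y$ whenever $y\in\DD\cap\partial\Omega_t$ for some $t$, and these times are dense. By Proposition~\ref{prop_char} again, all subsequential limits, for all admissible approximations, have the same law. Tightness then gives convergence.
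\end{proof}

Theorem~\ref{thm_SDE} follows from Theorem~\ref{thm_final} and Lemma~\ref{lem_apriori}. Theorem~\ref{thm_cvg} follows from Theorem~\ref{thm_final} and Lemma~\ref{lem_adm}.

\section{Singularity with respect to SLE$_8$}\label{sec_sing}

\begin{proof}[Proof of Theorem \ref{thm_sing}]
By Proposition~\ref{prop_limit}(iii), every arc has positive area. By Proposition~\ref{prop_limit}(i) and (A2), $\PP(z\in\gamma)=h(z)$ for almost every $z$.

We show that $\gamma$ contains no disc. Fix a closed disc $D\subset\Omega$, and condition on finitely many of the points $z_i$ forming an $r$-dense subset of $D$. If all of them are wired, their branches form a set $\pi$ connected to the wired arc. Let $G^{\delta,\mu}$ be the discrete Green function with $m^2$ replaced by $\mu$. Let $G_\pi^{\delta,\mu}$ be the same function with Dirichlet conditions also on $\pi$.

By the matrix-tree theorem, the probability of $\pi$ is the ratio of the determinants of the corresponding Laplacians. Differentiating its logarithm in $\mu$, we find that the probability of $\pi$ for the massive forest, divided by its probability for the spanning tree, equals
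\[
\exp\Big(-\int_0^{m^2}\delta^2\sum_x\big[G^{\delta,\mu}(x,x)-G_\pi^{\delta,\mu}(x,x)\big]\,d\mu\Big).
\]
Each term of the sum is nonnegative. It is the expectation of $G^{\delta,\mu}(\cdot,x)$ at the point where the killed walk from $x$ hits $\pi$. Let $x\in D$, let $r$ be small and let $\delta\ll r$. By the Beurling estimate, this walk hits $\pi$ within distance $\sqrt r$ of $x$ with probability at least $1/2$. The term is then at least $c\log(1/r)$, and the displayed ratio is at most $r^{c'}$ for some $c'=c'(m,D)>0$.

Summing over $\pi$, the probability that all the chosen points are wired is at most $r^{c'}$. Letting $\delta\to0$ and then $r\to0$, we see that almost surely $\xi_i=0$ for some $z_i\in D$. By Proposition~\ref{prop_limit}(i), $z_i\notin\gamma$. As $\gamma\cap\Omega$ is closed in $\Omega$, this proves (i).

The increments of $W$ on $[s,t]$ drive the curve $Z_s(\gamma[s,t])$, which is nowhere dense by (i). Every arc of SLE$_8$ has nonempty interior, so the two laws in (ii) are singular.

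Finally, switch the drift off when $\int_s^u\lambda_v^2\,dv$ reaches a constant $N$. By Novikov's criterion, the increments on $[s,t]$ of the resulting process have a law equivalent to that of $\sqrt8B$. They agree with those of $W$ on the event $\{\int_s^t\lambda_u^2\,du<N\}$. By singularity, this event has probability zero for every $N$.
\end{proof}

\end{document}
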